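\documentclass[11pt]{article}
\usepackage{fullpage,amsthm,amssymb,amsmath}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{THMMAIN}{Theorem \ref{thm:main}}
\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title{Coloring graphs without a fixed pivot-minor\\ with polynomially many colors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every graph $H$ there is an integer $d$ such that every graph with clique number $\omega$ and no pivot-minor isomorphic to $H$ has chromatic number at most $\omega^d$. This confirms a conjecture of Kim and Oum.
\end{abstract}

\section{Introduction}
Graphs are finite and simple. We write $\chi(G)$ for the chromatic number of a graph $G$ and $\omega(G)$ for its clique number. A hereditary class of graphs is \emph{$\chi$-bounded} if some function $f$ satisfies $\chi(G)\le f(\omega(G))$ for all its members $G$. It is \emph{polynomially $\chi$-bounded} if $f$ can be taken to be a polynomial. Bria\'nski, Davies, and Walczak~\cite{BDW} showed that the second property is strictly stronger than the first.

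Choi, Kwon, and Oum~\cite{CKO} proved that excluding a fan as a vertex-minor, or a cycle as a pivot-minor, gives a $\chi$-bounded class. Their bounds are exponential in $\omega$. They conjectured that any excluded pivot-minor gives a $\chi$-bounded class. Davies~\cite{DaviesVM} proved the corresponding conjecture of Geelen for vertex-minors, and also handled the pivot-minor-closed classes in which the chromatic number is controlled by balls of radius $2$. To our knowledge he has announced the general pivot-minor case as well, but we know of no published proof. Kim and Oum proposed the following stronger statement, and noted that it was open even for cycles.

\begin{conjecture}[Kim and Oum~\cite{KO}]\label{con:ko}
For every graph $H$, the graphs without a pivot-minor isomorphic to $H$ form a polynomially $\chi$-bounded class.
\end{conjecture}

Several consequences of Conjecture~\ref{con:ko} are known.
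\begin{itemize}
\item Excluding a cycle as a vertex-minor gives a polynomial bound, by Kim, Kwon, Oum, and Sivaraman~\cite{KKOS}.
\item So does bounded rank-width, by Bonamy and Pilipczuk~\cite{BP}. By the grid theorem of Geelen, Kwon, McCarty, and Wollan~\cite{GKMW}, this covers the exclusion of any circle graph as a vertex-minor, and in particular of any fan.
\item Circle graphs are polynomially $\chi$-bounded, by Davies and McCarty~\cite{DM}.
\item Excluding a pivot-minor gives the Erd\H{o}s--Hajnal property. This is due to Kim and Oum~\cite{KO} for cycles and to Davies~\cite{DaviesEH} in general.
\end{itemize}

We prove Conjecture~\ref{con:ko} in full.

\begin{THMMAIN}
For every graph $H$ there is an integer $d$ such that $\chi(G)\le\omega(G)^d$ for every graph $G$ with no pivot-minor isomorphic to $H$.
\end{THMMAIN}

The proof is arranged as follows. Section~\ref{sec:prelim} collects the tools, including the last two results above. In Subsection~\ref{sec:find} we suppose that the theorem fails. We find a vertex set $X$ and many sets $N_1,\dots,N_m$, each attached to a connected set anticomplete to $X$, such that the edges in $X$ whose ends are distinguished by every $N_i$ still need many colors. This is a variant of the multicovers of Chudnovsky, Scott, and Seymour~\cite{CSS}, which Davies~\cite{DaviesVM} also used. To lose only a polynomial, we build it from the delayed decomposition of Bourneuf and Thomass\'e~\cite{BT}. In Subsections~\ref{sec:clean} and~\ref{sec:join} we show that pivoting can merge vertices of the sets $N_i$ in arbitrary pairs. The merged vertices follow one of two adjacency rules. The first rule leads to line graphs (Subsection~\ref{sec:line}) and the second to circle graphs (Subsection~\ref{sec:circle}), and in both cases few colors suffice. Section~\ref{sec:discuss} has some remarks on the exponent $d$.

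\section{Preliminaries}\label{sec:prelim}
A vertex or vertex set is \emph{complete} to a disjoint set if all edges between them are present, \emph{anticomplete} to it if none are, and \emph{pure} to it in either case. We write $\omega(Y)$ for $\omega(G[Y])$. Adjacencies are elements of $\mathrm{GF}(2)$, and $[S]$ is $1$ if the statement $S$ holds and $0$ otherwise.

\subsection*{Pivot-minors}
We regard $V(G)$ as a basis of a vector space over $\mathrm{GF}(2)$ and extend adjacency to a bilinear form $\ip xy$. The \emph{trace} of $x$ on an edge $uv$ is $(\ip xu,\ip xv)$. \emph{Pivoting} $uv$ changes the adjacency of two other vertices exactly when their traces are distinct and nonzero, and exchanges the names of $u$ and $v$. A \emph{pivot-minor} is obtained by pivoting edges and deleting vertices. We say that $G$ \emph{excludes} $H$ if no pivot-minor of $G$ is isomorphic to $H$. A \emph{circle graph} is an intersection graph of chords of a circle.

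\begin{theorem}[Davies~\cite{DaviesEH}]\label{thm:eh}
For every graph $H$ there is $c>0$ such that every $n$-vertex graph excluding $H$ has a clique or an independent set of size at least $n^c$.
\end{theorem}

\begin{theorem}[Davies and McCarty~\cite{DM}]\label{thm:dm}
Every circle graph $G$ satisfies $\chi(G)\le7\omega(G)^2$.
\end{theorem}

To \emph{eliminate} an edge $uv$ is to pivot it and then delete $u$ and $v$. This adds $\ip xu\ip yv+\ip xv\ip yu$ to $\ip xy$. Equivalently, it turns each remaining vertex $x$ into the vector $x+\ip xvu+\ip xuv$.

\begin{lemma}\label{lem:solve}
Let $Z,D,B$ be disjoint vertex sets, where $Z$ is independent and no nonzero vector of $\spn D$ is orthogonal to $Z$. Suppose that for each $b\in B$ some $\hat b\in b+\spn D$ is orthogonal to $Z$. Then the graph on $B$ in which $b_1,b_2$ have adjacency $\ip{\hat b_1}{\hat b_2}$ is a pivot-minor.
\end{lemma}
\begin{proof}
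We use induction on $\abs D$, the case $D=\emptyset$ being trivial. Take $d\in D$ and a neighbor $z\in Z$ of $d$, and eliminate $zd$. The other vertices of $Z$ change by multiples of $z$, so they stay independent. Up to a multiple of $z$, a vector $x$ turns into $x+\ip xzd$. Hence the hypotheses hold for $Z\setminus\{z\}$ and $D\setminus\{d\}$, with each $\hat b$ changed by a multiple of $z$. This change does not affect $\ip{\hat b_1}{\hat b_2}$.
\end{proof}

\subsection*{Levelings}
A \emph{leveling} is a sequence $L_0,\dots,L_s$ of disjoint vertex sets such that $\abs{L_0}=1$ and, for $t\ge1$, each vertex of $L_t$ has a neighbor in $L_{t-1}$ and none in an earlier level. A path is \emph{vertical} if it has at most one vertex in each level. The shortening of two vertical paths in the next proof comes from~\cite{CKO}.

\begin{lemma}\label{lem:gate}
Let $L_0,\dots,L_s$ be a leveling with union $A$, and let $u,v$ be vectors supported outside $A$. Let $p\in L_i$ and $q\in L_j$, where $j-i$ is even and nonnegative. Suppose that $\ip pu=\ip qv=1$, that $u$ is orthogonal to the levels before $L_i$, and that $v$ is orthogonal to the levels before $L_j$. Then eliminating edges within $A$ turns some vertex of $A$ into a vector $\kappa\in\spn(\{p,q\}\cup L_0\cup\dots\cup L_{j-1})$ with $\ip\kappa u=\ip\kappa v=1$.
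\end{lemma}
\begin{proof}
We may assume that $\ip pv=0$, as otherwise $\kappa=p$ works. Take a vertical path $q=q_j,q_{j-1},\dots,q_i$ with $q_t\in L_t$, ending at $p$ if possible. For $t\equiv j\pmod2$, eliminating $q_{j-1}q_{j-2},\dots,q_{t+1}q_t$ turns $q$ into $\kappa_t=q_j+q_{j-2}+\dots+q_t$, and $\ip{\kappa_t}v=1$. So we may assume that every $\kappa_t$ is orthogonal to $u$. Then $q_i\ne p$, and $p$ has no neighbor among $q_{i+1},\dots,q_j$.

Take shortest possible vertical paths from $p$ and $q_i$ to a common vertex $z$ in an earlier level. Apart from their edges at $z$, every edge between the two paths lies within a level. If the neighbor $z_1$ of $z$ on the first path is not $p$, eliminate $zz_1$. This gives a shorter pair of paths of the same kind, with the other neighbor of $z$ in the role of $z$. Eventually $z$ is adjacent to $p$ and $q_i$, and we eliminate $zp$. These steps add $p$ and a vector of $\spn(L_0\cup\dots\cup L_{i-1})$ to $q_i$, and leave $q_{i+1},\dots,q_j$ unchanged. Shortening the path $q_j\cdots q_i$ as before now gives the required $\kappa$.
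\end{proof}

\subsection*{Exponents}
Let $F$ be a spanning subgraph of $G[X]$. Its \emph{exponent} $e(F)$ is the least real $e\ge0$ such that $\chi(F[Y])\le\omega(Y)^e$ for all nonempty $Y\subseteq X$. Note that cliques are measured in $G$. Product colorings and disjoint palettes give
\begin{equation}\label{eq:exp}
e(F_1\cup F_2)\le e(F_1)+e(F_2),\qquad e(F)\le\log_2q+\max_ie(F[X_i])\quad\text{if }X=X_1\cup\dots\cup X_q.
\end{equation}
Given $q$ equivalence relations on $X$, two vertices are \emph{related} if they are equivalent in at least one of them. Deleting from $G[X]$ the edges with related ends gives a \emph{$q$-reduct} of $G[X]$. The next proof follows Wagon~\cite{Wagon}.

\begin{lemma}\label{lem:wagon}
Let $F$ be a $q$-reduct of $G[X]$. If $e(F)$ is large enough in terms of $q$ and $k$, then some edge of $F$ is anticomplete in $G$ to a set $X'\subseteq X$ with $e(F[X'])\ge k$.
\end{lemma}
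\begin{proof}
Suppose there is no such edge. Let $Y\subseteq X$, let $w=\omega(Y)$, and let $Q$ be a maximum clique of $F[Y]$. The vertices in $Q$ or related to a vertex of $Q$ are covered by $(q+1)w$ independent sets of $F$. Every other vertex of $Y$ has a non-neighbor in $Q$. Those with a given unique non-neighbor in $Q$ are independent in $F$, since $Q$ is maximum. Each remaining vertex is anticomplete to an edge of $Q$. Thus $\chi(F[Y])\le(q+2)w+w^{k+2}$.
\end{proof}

\section{Coloring graphs without $H$ pivot-minors}
\begin{theorem}\label{thm:main}
For every graph $H$ there is an integer $d$ such that $\chi(G)\le\omega(G)^d$ for every graph $G$ with no pivot-minor isomorphic to $H$.
\end{theorem}

We fix $H$, and all constants may depend on it. Since $H$ may be replaced by any graph containing it as an induced subgraph, we assume that it has minimum degree at least $3$.

\subsection{Finding long multicovers}\label{sec:find}
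A \emph{multicover} consists of a graph $G$ excluding $H$ and disjoint vertex sets $X,A_1,N_1,\dots,A_m,N_m$ such that for each $i$,
\begin{itemize}
\item some leveling $L_0,\dots,L_s$ with $s\ge1$ has $A_i=L_0\cup\dots\cup L_{s-1}$ and $N_i=L_s$, and
\item $A_i$ is anticomplete to $X$ and to $A_j\cup N_j$ for all $j>i$.
\end{itemize}
The indices $i$ are the \emph{rows}, and the vertices of $N_i$ are the \emph{ports} of row $i$. A set is \emph{rainbow} if it has at most one port in each row. Let $F$ be the $m$-reduct of $G[X]$ formed by the edges whose ends have different neighborhoods in every $N_i$. The \emph{exponent} of the multicover is $e(F)$, and its \emph{order} is $\min(m,e(F))$.

A \emph{restriction} is obtained by deleting rows and replacing $X$ and the sets $N_i$ by subsets. Deleting a row does not decrease the exponent. A class of multicovers is \emph{rich} if it is closed under restriction and has members of arbitrarily large order. For every $m$, a rich class has members with exactly $m$ rows and arbitrarily large exponent.

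\begin{proposition}\label{prop:find}
If Theorem~\ref{thm:main} fails for $H$, then the class of all multicovers is rich.
\end{proposition}

The tree in the next proof is the delayed decomposition tree of~\cite{BT}. The allocation of colors adapts the substitution argument of Chudnovsky, Penev, Scott, and Trotignon~\cite{CPST}.

\begin{lemma}\label{lem:decomp}
Let $G$ exclude $H$, and let $F$ be a $q$-reduct of $G[X]$ whose exponent is large enough in terms of $q$ and an integer $k\ge1$. Then there are disjoint sets $L_0,\dots,L_s,Z\subseteq X$, with $s\ge1$ and $\abs{L_0}=1$, such that
\begin{enumerate}[\normalfont(1)]
\item for $t<s$, each vertex of $L_t$ is pure to $Z\cup L_{t+2}\cup\dots\cup L_s$,
\item for $t\ge1$ and $v\in L_t$, some vertex of $L_{t-1}$ has different adjacencies to $v$ and to $Z$, and
\item the edges of $F[Z]$ whose ends have different neighborhoods in $L_s$ form a graph of exponent greater than $k$.
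\end{enumerate}
\end{lemma}
\begin{proof}
By shrinking $X$, we may assume that $\chi(F)=\omega^{e(F)}$, where $\omega=\omega(X)\ge2$. We build a tree of subsets of $X$ with root $X$. A node $Z$ is a \emph{module} if every vertex of $X\setminus Z$ is pure to it. If $Z$ is not a module, its children are the classes of vertices with equal neighborhoods in $X\setminus Z$. A module with at least two vertices has children $\{v\}$ and $Z\setminus\{v\}$ for some $v\in Z$. A singleton has itself as its only child. Observe that if $Z_1,Z_2$ are distinct siblings, then each child of $Z_1$ is pure to each child of $Z_2$. Let $F_Z$ consist of the edges of $F$ between different children of $Z$.

Suppose that $e(F_Z)>k$ for some $Z$. Then $F_Z$ is not bipartite, so $Z$ is not a module. Let $Z_0\supset Z_1\supset\dots\supset Z_{s+1}=Z$ be the path from the nearest ancestor that is a module, and put $L_t=Z_t\setminus Z_{t+1}$. Every vertex of $X\setminus Z_t$ is pure to $Z_{t+1}$. This gives (1) and (3), and it gives $s\ge1$ because $F_Z$ is not bipartite. For $t\ge1$, each $v\in L_t$ is distinguished from $Z_{t+1}$ by a vertex outside $Z_t$. That vertex is not pure to $Z_t$, so it lies in $L_{t-1}$. This gives (2).

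Now suppose that $e(F_Z)\le k$ for all $Z$. We bound $\chi(F)$ by a polynomial in $\omega$, a contradiction. Let $T=\omega^k$. A node is \emph{big} if it contains $qT+2$ pairwise unrelated vertices that are independent in $G$. If $Z$ is not big, then by Theorem~\ref{thm:eh} a maximal set $S$ of pairwise unrelated vertices of $Z$ has size polynomial in $\omega$, and $\chi(F[Z])\le(q+1)\abs S$. The maximal nodes that are not big are disjoint. So it suffices to color, for each $p\in\{0,1,2\}$, the union $F^p$ of the graphs $F_Z$ over big nodes of depth $p$ modulo $3$. With $d=2k+4$, we prove by induction that every such node $L$ satisfies
\[\chi(F^p[L])\le2Tw^d,\qquad\text{where }w=\omega(L).\]

Call the nodes three levels below $L$ \emph{pieces}. Each edge of $F^p[L]$ lies in $F_L$ or inside a big piece. Two pieces joined by an edge of $F_L$ are complete to each other. Group $0$ consists of the pieces that are not big, and its union needs at most $T$ colors. For $j\ge1$, group $j$ consists of the big pieces with clique number in $(w/2^{j+1},w/2^j]$. The other pieces are \emph{heavy}.

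Let $\Gamma$ be the graph on group $j\ge1$ in which two pieces are adjacent if they are complete to each other and lie in different children of $L$. We claim that $\chi(\Gamma)\le2^{(j+1)k}$. Pieces with the same parent are nonadjacent twins in $\Gamma$, so we keep only one piece for each parent. Then any two kept pieces are pure to each other. From each take an independent set of $qT+2$ pairwise unrelated vertices, and let $Y$ be the union. Then $\omega(Y)\le2^{j+1}$, so $F_L[Y]$ has a coloring with at most $\min(T,2^{(j+1)k})$ colors. Give each piece a color that occurs on at least $q+1$ of its chosen vertices. A vertex is related to at most $q$ of these, so adjacent pieces get different colors. This proves the claim. By induction, the union of group $j$ needs at most
\[2^{(j+1)k}\cdot2T(w/2^j)^d\le2^{-j-2}Tw^d\]
colors. We give the groups disjoint subsets of a palette of $2Tw^d$ colors.

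Consider a heavy piece with clique number $w-x$. In $F_L$ it has no edge to another heavy piece, no edge to group $0$ unless $x\ge1$, and no edge to group $j\ge1$ unless $2^{-j-1}<x/w$. So it must avoid at most $Tx+Txw^{d-1}$ colors. At least $2Tw^{d-1}(w-x)\ge2T(w-x)^d$ colors remain, which is enough by induction.
\end{proof}

Suppose that $X$ and each $N_i$ of a multicover are partitioned into boundedly many parts. By~\eqref{eq:exp}, we can restrict each of these sets to one part and keep the exponent as large as we wish, provided that it was large enough in terms of the numbers of rows and parts. We call this \emph{refining}. In particular we can refine \emph{with respect to} a set $W$ of bounded size, so that $X$ and the sets $N_i$ avoid $W$ and each vertex of $W$ is pure to each of them.

\begin{proof}[Proof of Proposition~\ref{prop:find}]
By assumption, multicovers with no rows have unbounded exponent. Given a multicover with $m$ rows and very large exponent, we add a row and keep the exponent large.

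Suppose that we apply Lemma~\ref{lem:decomp} to a reduct contained in $F$. If no vertex of $L_0\cup\dots\cup L_{s-1}$ is complete to $Z$, then $L_0,\dots,L_s$ is a leveling that gives a new row, with $Z$ in place of $X$. So we may assume that every such application gives a vertex complete to $Z$.

Apply the lemma to $F$, and let $z'$ be complete to the resulting set $Z_1$. Apply it to $F[Z_1]$ to get $L_0,\dots,L_s,Z_2$. Put $N=L_s$, and let $F'$ be the $(m+1)$-reduct in (3). Apply the lemma to $F'$, and let $z\in Z_2$ be complete to the resulting set $Z_3$. By Lemma~\ref{lem:wagon}, some $o\in Z_3$ is anticomplete to a set $X'\subseteq Z_3$ with $e(F'[X'])$ large. By~\eqref{eq:exp}, we may shrink $N$ so that $z$ and $o$ are pure to it.

If $o$ is complete to $N$, then the leveling $\{o\},N$ gives a new row for $X'$. Otherwise eliminate $zo$. The vertex $z'$ has trace $(1,1)$, the vertices of $X'$ have trace $(1,0)$, and those of $N$ all have trace $(0,0)$ or all have trace $(1,0)$. A vertex of $L_{s-1}$ has trace $(1,1)$ if it is complete to $X'$, and $(0,0)$ otherwise. So $G[X'\cup N]$ does not change, and $\{z'\}\cup L_{s-1}$ becomes anticomplete to $X'$. If $z$ was anticomplete to $N$, then $\{z'\},N$ is now a leveling. If $z$ was complete to $N$, then $\{z'\},L_{s-1},N$ is now a leveling, by (2). No edge at an old set $A_i$ changes, and the neighborhood in $X'$ of each old port is either kept or complemented. Hence we have the required multicover.
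\end{proof}

\subsection{Cleaning a multicover}\label{sec:clean}
A multicover is \emph{clean} if for all $j<i$, each vertex of $A_i$ is pure to $N_j$.

\begin{proposition}\label{prop:clean}
If the class of all multicovers is rich, then so is the class of clean multicovers.
\end{proposition}

We need two lemmas, both of which will be used again later.

\begin{lemma}\label{lem:edge}
Suppose that the exponent of a multicover is large enough in terms of $k$ and the number of rows. Then $G[X]$ has an edge that is anticomplete to a set $X'\subseteq X$ with $e(F[X'])\ge k$, and on which the ports of each row have at least three different traces.
\end{lemma}
\begin{proof}
The vertices pure to some $N_i$ are covered by $2m$ independent sets of $F$, and we remove them. Fix one port in each row, and shrink $X$ so that these ports are pure to it. By~\eqref{eq:exp}, Lemma~\ref{lem:wagon} still applies. On the edge it gives, each row has a trace with equal coordinates and a trace with different coordinates. These two traces agree in one coordinate. Neither coordinate is constant on the row, so there is a third trace.
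\end{proof}

For the second lemma, let $P$ and $Y$ be disjoint vertex sets of a graph. Let $K_1,\dots,K_n$ be disjoint subsets of $P\cup Y$, called \emph{cells}. Each cell is labeled bijectively by $1,\dots,r$, and each label occurs only in $P$ or only in $Y$. Suppose there is a function $\sigma$, depending only on the label, such that for $u\in K_i$ and $v\in K_j$ with $i<j$,
\[\ip uv=0\ \text{ if }u,v\in Y,\qquad \ip uv=\sigma(u)\ \text{ if exactly one of $u,v$ is in }Y.\]
Divide the sequence into runs of $r+2$ consecutive cells, and call the second last cell of each run \emph{active}. Let $D_0\subseteq P$ consist of vertices of the last cells of the runs, such that in each last cell $D_0$ realizes every value of $\sigma$ on $P$.

\begin{lemma}\label{lem:local}
In this setting there are a set $D\subseteq D_0$ and an independent set $Z\subseteq Y$, contained in the inactive cells, with the following properties. No nonzero vector of $\spn D$ is orthogonal to $Z$. For each $a\in P$ in an active cell, some $\hat a\in a+\spn D$ is orthogonal to $Z$. For each $y\in Y$ in an active cell, $\ip{\hat a}y$ equals $\ip ay+\sigma(y)$ if $a$ and $y$ are in the same cell, and equals $0$ otherwise.
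\end{lemma}
\begin{proof}
For each run and each label $t$ occurring in $Y$, put into $Z$ the vertex labeled $t$ in the $t$-th cell of the run. Let $D$ be a maximal subset of $D_0$ whose neighborhoods in $Z$ are linearly independent. The vertex $a$ has the same neighborhood in $Z$ as a vertex of $D_0$ in the next cell, so $\hat a$ exists. Let $y^-\in Z$ have the same run and label as $y$. Then $\ip{\hat a}y=\ip{\hat a}{y+y^-}$. The vector $y+y^-$ is orthogonal to $D_0$ and to the vertices of $P$ in the other active cells. If $a$ is in the cell of $y$, then $\ip a{y^-}=\sigma(y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:clean}]
Let $V(H)=\{1,\dots,h\}$, and let $n$ be large in terms of $h$. Take a multicover with very many rows and an exponent that is large in terms of the number of rows. Order each $A_i$ so that its levels appear in order. By refining, we may assume the following for all $j<i$: either $N_j$ is anticomplete to $A_i$, or all its ports have neighbors in $A_i$ and their first neighbors lie in levels of the same parity.

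We choose $n$ cells in turn. A cell consists of an edge from Lemma~\ref{lem:edge} and, from each row, three ports with different traces on that edge. After choosing a cell, we replace $X$ by $X'$. We then refine with respect to the cell and the first neighbors of its ports in all sets $A_i$. By Ramsey's theorem we can keep many rows so that, in the final multicover, the same one of the following holds for all $j<i$:
\begin{enumerate}[(a)]
\item $A_i$ is anticomplete to $N_j$;
\item some vertex of $A_i$ is complete to $N_j$;
\item neither (a) nor (b) holds.
\end{enumerate}
In case (a) the multicover is clean. In case (b), keep every second row $j$ other than the last row, and replace $A_j$ by a single vertex of $A_{j+1}$ that is complete to $N_j$. Refining with respect to these vertices gives a clean multicover. We show that (c) is impossible. In that case the refinements ensure that, for $j<i$, ports of row $j$ from different cells have different first neighbors in $A_i$.

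For each cell and row, record the traces of the three ports, their adjacencies to the final $X$, and the adjacencies of the two ends of the edge to the final $N_i$. Applying the pigeonhole principle to rows and then to cells, we may assume that all records are equal. Choose rows $\rho_1<\dots<\rho_{h+1}$ with $h!$ other rows between any two consecutive ones. Keep in the cells only the ports of the rows $\rho_\alpha$. Apply Lemma~\ref{lem:local}, with $P$ the set of these ports and with $D_0$ in row $\rho_{h+1}$.

To each pair $\alpha<\beta$ in $V(H)$ assign its own active cell, with edge $yy'$ say. In this cell choose ports $a_{\alpha\beta}$ of row $\rho_\alpha$ and $a_{\beta\alpha}$ of row $\rho_\beta$, whose traces differ from each other and from $(\sigma(y),\sigma(y'))$. Then $\hat a_{\alpha\beta}$ and $\hat a_{\beta\alpha}$ have linearly independent traces on $yy'$, and trace $(0,0)$ on the edges of the other active cells.

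Fix $\alpha$. At least $h-2$ of the rows between $\rho_\alpha$ and $\rho_{\alpha+1}$ rank the $h-1$ ports $a_{\alpha\beta}$ ($\beta\ne\alpha$) by their first neighbors in the same order, say $a_1,\dots,a_{h-1}$. For $t=2,\dots,h-1$, apply Lemma~\ref{lem:gate} in a different one of these rows. We use $u=a_1+\dots+a_{t-1}$ and $v=a_t$, and $p,q$ are the first neighbors of $a_1,a_t$. We get a vertex $\kappa_t$ that is adjacent to $a_t$, nonadjacent to $a_{t+1},\dots,a_{h-1}$, and orthogonal to $a_1+\dots+a_{h-1}$. It is anticomplete to $X$, to the edges of all cells, and to the ports of the rows $\rho_\beta$ with $\beta>\alpha$.

Do this for all $\alpha$. The eliminations change no adjacency at an end of the edge of a cell. Let $Z'$ be the set of all the vertices $\kappa_t$, and let $D'$ be the set of all the ports $a_2,\dots,a_{h-1}$. Then $Z\cup Z'$ is independent, and the adjacency matrix between $Z'$ and $D'$ is triangular with unit diagonal. So for each $\alpha$ there is a vector $x_\alpha$ orthogonal to $Z'$ that is the sum of $\sum_\beta a_{\alpha\beta}$ and some ports of $D'$ in later rows. Let $\hat x_\alpha$ be obtained from $x_\alpha$ by replacing each port $a$ by $\hat a$. Since $D$ is anticomplete to $Z'$, Lemma~\ref{lem:solve} applies to $Z\cup Z'$ and $D\cup D'$. It gives a pivot-minor consisting of $\hat x_1,\dots,\hat x_h$ and the edges of the active cells, which form an induced matching.

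Eliminating the edge assigned to $\alpha<\beta$ adds $fg^{\mathsf T}+gf^{\mathsf T}$ to the adjacency matrix of $\hat x_1,\dots,\hat x_h$, where $f_\gamma$ and $g_\gamma$ are the coefficients of $a_{\alpha\beta}$ and $a_{\beta\alpha}$ in $x_\gamma$. The last nonzero entries of $f$ and $g$ are in positions $\alpha$ and $\beta$. So, reading the entries above the diagonal column by column, the last nonzero entry of $fg^{\mathsf T}+gf^{\mathsf T}$ is in position $(\alpha,\beta)$. These matrices therefore span all symmetric matrices with zero diagonal. Eliminating a suitable set of the edges gives $H$, a contradiction.
\end{proof}

\subsection{Joining ports from different rows}\label{sec:join}
Let $\varepsilon\in\mathrm{GF}(2)$. A \emph{ported graph of type $\varepsilon$} is a set of vertices, some of them called ports, with a bilinear form $\varphi$ on their span. We require that $\varphi(v,v)=0$ for each vertex $v$, and that for distinct vertices $u,v$,
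\[\varphi(u,v)+\varphi(v,u)=\varepsilon\,[\text{$u$ and $v$ are both ports}].\]
Thus the ports form a graph if $\varepsilon=0$ and a tournament if $\varepsilon=1$. To \emph{join} two ports $a,b$ is to replace them by the non-port $a+b$. A \emph{closure} is the graph obtained by joining some disjoint pairs of ports and deleting the other ports. A ported graph is \emph{safe} if all its closures exclude $H$.

Safety is preserved by deleting vertices and by joining ports. It is also preserved by eliminating an edge between non-ports, and by the operation of Lemma~\ref{lem:solve} when $Z$ and $D$ consist of non-ports, where $\hat b$ is a port if $b$ is. Indeed, these last two operations are linear and so commute with taking closures.

A \emph{system of type $\varepsilon$} consists of a set $X$ of non-ports, disjoint sets $N_1,\dots,N_m$ of ports, and values $\varphi(u,v)$ that make every rainbow set a safe ported graph of type $\varepsilon$. No values are given for two ports in the same row. We write $G[X]$ for the graph on $X$. We define $F$, exponent, order, restrictions, and rich classes as for multicovers. Refining and Lemma~\ref{lem:edge} apply without change. Complementing $\varphi$ between all pairs of ports, or between $X$ and all ports, changes neither $F$ nor any closure.

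\begin{proposition}\label{prop:join}
If the class of clean multicovers is rich, then for some $\varepsilon$ the class of systems of type $\varepsilon$ is rich.
\end{proposition}
\begin{proof}
Fix $m$, and take a clean multicover with many more than $m$ rows and very large exponent. For $t=1,\dots,2m$ in turn, let $o_t$ be an end of an edge from Lemma~\ref{lem:edge}, and choose a neighbor and a non-neighbor of $o_t$ in each row. Then replace $X$ by $X'$ and refine with respect to the chosen vertices. Of the two ports chosen in row $i$ at step $t$, let $d_{i,t}$ be the one whose adjacency to $o_t$ differs from that of the final $N_i$.

By Ramsey's theorem, we can keep $m$ rows so that the following hold for each $t$. The adjacency of $o_t$ to $N_i$ and that of $d_{i,t}$ to $X$ do not depend on $i$. For $j\ne i$, the adjacency of $d_{i,t}$ to $N_j$ is $c_t+\varepsilon_t[i<j]$ for some constants $c_t,\varepsilon_t$. The same values apply to the vertices chosen after step $t$. Keep $m$ indices $t$ with the same value $\varepsilon_t=\varepsilon$, and renumber them in order. For $a\in N_i$ and $b\in N_j$ with $i\ne j$, put $\varphi(a,b)=\ip ab+\varepsilon[i<j]$. On pairs meeting $X$, let $\varphi$ be adjacency. We show that this is a system, by realizing each closure as a pivot-minor of $G$.

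Let $a_t\in N_{i_t}$ and $b_t\in N_{j_t}$ for $t=1,\dots,n$, with all $2n$ rows distinct. Put
\[x_t=a_t+b_t+d_{i_t,t}+d_{j_t,t}.\]
Each of the $2n$ rows $i$ contains two of these ports, and Lemma~\ref{lem:gate} turns a vertex of $A_i$ into a common neighbor $\kappa_i$ of the two. Since the multicover is clean, $x_t$ is orthogonal to $A_i$ unless $i\in\{i_t,j_t\}$. So these eliminations do not change the form on the vectors $x_t$ and the vertices of $X$.

Let $Z$ consist of the vertices $\kappa_i$ and $o_1,\dots,o_n$. It is independent and is orthogonal to $X$ and to every $x_t$. Let $D$ consist of the ports $b_t,d_{i_t,t},d_{j_t,t}$. A vector of $\spn D$ orthogonal to every $\kappa_i$ has an even number of ports in each row, as we see by considering the first row where this fails. So it is a sum of vectors $b_t+d_{j_t,t}$. If it is nonzero, it is not orthogonal to $o_t$ for the least $t$ involved. By Lemma~\ref{lem:solve}, the graph on $X\cup\{x_1,\dots,x_n\}$ is a pivot-minor of $G$.

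For $y\in X$ we have $\ip{x_t}y=\varphi(a_t+b_t,y)$. For $s<t$, let $\theta$ be the sum of $[i<j]$ over $i\in\{i_s,j_s\}$ and $j\in\{i_t,j_t\}$. Split $x_s$ into $a_s+b_s$ and $d_{i_s,s}+d_{j_s,s}$, and split $x_t$ likewise. Each of the three products involving the ports $d_{i,s}$ or $d_{i,t}$ equals $\varepsilon\theta$. Hence
\[\ip{x_s}{x_t}=\ip{a_s+b_s}{a_t+b_t}+3\varepsilon\theta=\varphi(a_s+b_s,a_t+b_t).\]
Thus there are systems of arbitrarily large order, and one type occurs for unboundedly large orders.
\end{proof}

A sequence of disjoint cells is \emph{uniform} if for each vertex $u$ of a cell, $\varphi(u,\cdot)$ is constant on the ports of all later cells and constant on the non-ports of all later cells. In a system we also require the union of the cells to be rainbow.

Suppose that, in a rich class, every member of large enough order contains a certain rainbow configuration of bounded size. Then there are arbitrarily long uniform sequences of such configurations. To see this, choose one, delete its rows, and refine with respect to it. Keep many rows on which the resulting constants agree, and repeat. By passing to a subsequence, we always assume that the cells are labeled copies of one another with the same constants. So if long uniform sequences of a configuration are impossible, then the members without that configuration form a rich class.

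\subsection{Obtaining line graphs from systems of type $0$}\label{sec:line}
\begin{proposition}\label{prop:line}
There is no rich class of systems of type $0$.
\end{proposition}

A \emph{link} is a pair of adjacent ports. A \emph{tripod} is an induced subgraph formed by three paths from a vertex, its \emph{center}, to three distinct ports. The paths share only the center and contain no other ports, and one of them may have length $0$. Tripods in a system are required to be rainbow.

\begin{lemma}\label{lem:network}
There is $n$ such that no safe ported graph of type $0$ contains $n$ tripods and $n$ links, all pairwise disjoint and anticomplete.
\end{lemma}
\begin{proof}
Expand each vertex of $H$ into a tree to obtain a cubic graph $H'$. Take a tripod for each vertex of $H'$. For each edge of $H'$, connect the two tripods through a chain of two or three links by joining ports. We obtain a subdivision of $H'$, and can arrange that the edges of the trees become even paths and the other edges become odd paths. Eliminating an edge between two vertices of degree $2$ shortens a path by $2$. Once an even path has length $2$, eliminating one of its edges identifies its ends. Treating first the even paths and then the odd ones gives $H$.
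\end{proof}

We will use the following way to \emph{cut} an ordered ported graph. Let $z,o$ be consecutive adjacent non-ports, let $L$ be the set of vertices before them, and let $R$ be the set of vertices after them. Suppose that $o$ is anticomplete to $R$. Suppose also that, within $\{z,o\}\cup R$, each vertex of $L$ has either no neighbors or exactly the neighbors $z$, $o$, and those of $z$ in $R$. Then eliminating $zo$ deletes all edges between $L$ and $R$ and changes nothing else.

\begin{lemma}\label{lem:tails}
If there is a rich class of systems of type $0$, then there is one such that, for some $k$, no port of a member is complete to the ports of a restriction of order at least $k$ that omits its row.
\end{lemma}
\begin{proof}
Suppose not. Then for every $k$, every system of large enough order has such a port. By complementing between the ports, the same holds with ``anticomplete'' in place of ``complete''. So there are arbitrarily long rainbow sequences of ports, each complete (kind $1$) or anticomplete (kind $0$) to all later ones, with any prescribed pattern of kinds.

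Begin the sequence with many ports of kind $0$. Joining one of these to a later port turns the later port into a non-port with the same adjacencies. A non-port of kind $1$ followed by three ports of kind $0$ is a tripod. A port of kind $1$ followed by a port of kind $0$ is a link. After each tripod or link, place non-ports $z,o$ of kinds $1,0$, and cut there. This contradicts Lemma~\ref{lem:network}.
\end{proof}

\begin{lemma}\label{lem:notripod}
The class in Lemma~\ref{lem:tails} can be chosen so that no member has a tripod.
\end{lemma}
\begin{proof}
Suppose not. Then every member of large enough order has a tripod, and also has a set that becomes a tripod when we complement between $X$ and the ports. Build a long uniform sequence in which each cell contains one set of each kind, and also an edge $oo'$ from Lemma~\ref{lem:edge} with three ports having different traces on it. By Lemma~\ref{lem:tails}, ports in different cells are nonadjacent. Call a non-port \emph{quiet} if it is anticomplete to the non-ports of later cells. By Lemma~\ref{lem:edge} we can make $o$ and $o'$ quiet. Two of the three ports have distinct nonzero traces on $oo'$, so they form a link either before or after $oo'$ is eliminated.

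For a port $u$, let $\sigma(u)$ be its adjacency to the non-ports of later cells. For a non-port $u$, let $\sigma(u)$ be its adjacency to the ports of later cells.

\medskip
\textbf{Case 1}: $\sigma$ has the same value on all ports and all quiet vertices.

By complementing between $X$ and the ports, we may assume that this value is $0$. Then ports and quiet vertices have no neighbors in later cells. If all non-ports are quiet, the cells are pairwise anticomplete, contrary to Lemma~\ref{lem:network}. So let $z$ be a non-port that is not quiet. If $\sigma(z)=1$, then $z$ forms a tripod with ports from three later cells. If $\sigma(z)=0$, then $z$ forms a tripod with three later copies of $o$, each taken with an adjacent port of its own cell. After each such tripod, cut using copies of $z$ and $o$ from the next two cells. Taking links from the remaining cells, we again contradict Lemma~\ref{lem:network}.

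\medskip
\textbf{Case 2}: $\sigma(a)\ne\sigma(y)$ for some port $a$ and some quiet vertex $y$.

We may assume that $\sigma(a)=0$ and $\sigma(y)=1$. Delete all non-ports that are not quiet. Reserve the copies of $a$ in many initial cells; they have no neighbors in later cells. Unite the remaining cells in consecutive fours, and apply Lemma~\ref{lem:local} to the united cells. Choose $D_0$ with at most one port from each original cell, so that it is independent and anticomplete to the ports of active cells. Turn the ports of $D$ into non-ports by joining them to reserved ports, and apply Lemma~\ref{lem:solve}.

In the resulting safe ported graph, the active cells are pairwise anticomplete. Within a cell, the only change is that each non-port with $\sigma=1$ is complemented towards the ports. So the fourth copy of $y$ forms a tripod with the first three copies of $a$. Each copy of $oo'$ still has three different traces and so gives a link. This contradicts Lemma~\ref{lem:network}.
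\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:line}]
Suppose otherwise, and take $k$ and a rich class from Lemmas~\ref{lem:tails} and~\ref{lem:notripod}. We bound the exponent of its members with $k+7$ rows, which is a contradiction.

Let $T$ be the graph on the ports, with edges only between different rows. It has no rainbow induced path on three vertices, as that would be a tripod. We claim that in a component of $T$ meeting at least three rows, any two ports in different rows are adjacent. Such a component has a rainbow path on three vertices, and hence a triangle. Extend the triangle to a maximal set $K$ with the claimed property. If $v\notin K$ has a neighbor $a\in K$, then $v$ is adjacent to every port of $K$ outside the rows of $v$ and $a$. Using one of those ports, $v$ is also adjacent to the ports of $K$ in the row of $a$. This contradicts maximality, and proves the claim.

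No $y\in X$ has three neighbors in distinct rows and distinct components of $T$. So after deleting at most two rows, its neighbors lie in at most two components. After deleting at most four more rows, each component containing a neighbor of $y$ contains neighbors of $y$ in at least three rows. Let $\pi(y)$ be the set of these components. By~\eqref{eq:exp}, we may assume that the deleted rows and $\abs{\pi(y)}$ are the same for all $y$. We delete those rows. The ports in the arguments below can then always be chosen in distinct rows. If $\abs{\pi(y)}=0$, then $F$ has no edges.

Suppose that $\abs{\pi(y)}=1$, and order the components of $T$. An induced path $yy'y''$ with three distinct values of $\pi$ extends to a tripod with center $y'$. So the edges of $G[X]$ between different values of $\pi$ form a comparability graph, which has exponent at most $1$. Now fix a component $C$. Restricting to the vertices with $\pi(y)=\{C\}$ and the ports in $C$ does not change $F$ on these vertices. A port of $C$ is complete to the ports of $C$ in the other rows, of which there are at least $k$. By Lemma~\ref{lem:tails}, $F$ has exponent less than $k$ on these vertices. Hence $e(F)\le k+1$.

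Suppose that $\abs{\pi(y)}=2$, say $\pi(y)=\{C,C'\}$. If $y$ has a non-neighbor $a'\in C$, take neighbors $a\in C$ and $b\in C'$ of $y$. Then $\{a,a',y,b\}$ is a tripod with center $a$. So $y$ is complete to both components, and vertices with equal $\pi$ are nonadjacent in $F$. If $\pi(y)\cap\pi(y')=\emptyset$, then $y$ and $y'$ are nonadjacent, since otherwise there is a tripod with center $y$. If $\pi(y)\cap\pi(y')=\{C\}$, then they are adjacent, since otherwise there is a tripod with center in $C$. For $Y\subseteq X$, the simple graph with edge set $\{\pi(y):y\in Y\}$ therefore has maximum degree at most $\omega(Y)$, and a proper coloring of its edges gives a proper coloring of $F[Y]$. Thus $\chi(F[Y])\le2\omega(Y)-1$.
\end{proof}

\subsection{Obtaining circle graphs from systems of type $1$}\label{sec:circle}
\begin{proposition}\label{prop:circle}
There is no rich class of systems of type $1$.
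\end{proposition}

For ports $a,b$, we write $a\to b$ if $\varphi(a,b)=1$. If the ports are linearly ordered by $\to$, then $a+b$ is adjacent to exactly the ports between $a$ and $b$. Two joined pairs are then adjacent exactly when they cross. Every obstruction in this subsection reduces to the following one.

\begin{lemma}\label{lem:triangles}
There is $n_0$ such that no safe ported graph of type $1$ has a uniform sequence of $n_0$ directed triangles of ports.
\end{lemma}
\begin{proof}
Consider a long uniform sequence of triangles $a_j\to b_j\to c_j\to a_j$. By passing to a subsequence, relabeling, and reversing all arcs if necessary, we may assume that $a_j$ and $b_j$ have arcs to all later triangles and that all $c_j$ behave alike. The tournament is then obtained from one of the linear orders
\[a_1b_1c_1\,a_2b_2c_2\cdots a_nb_nc_n\qquad\text{and}\qquad a_1b_1\,a_2b_2\cdots a_nb_n\,c_n\cdots c_2c_1\]
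by reversing the arcs between $a_j$ and $c_j$.

Assign widely spaced triangles to the edges of $H$. For each assigned triangle $abc$, keep one port from each of five nearby triangles, so as to have ports $p''<p'<p$ just before $a$ and ports $q<q'$ just after $c$. Delete all other ports of unassigned triangles. Let $Z$ consist of all the joined pairs $p'+b$ and $p''+q'$. No two of them cross, so $Z$ is independent. Give the pair $\{p,a\}$ to one end of the edge of $H$, and the pair $\{c,q\}$ to the other end.

If a vertex $\alpha$ of $H$ receives the pairs $\{u_1,v_1\},\dots,\{u_t,v_t\}$, form the non-ports $v_1+u_2$, $v_2+u_3$, \dots, $v_t+u_1$, and let $x_\alpha$ be their sum. Each pair $\{u_i,v_i\}$ is consecutive in the order, so $x_\alpha$ is orthogonal to $Z$. Conversely, consider a sum of these non-ports, over all $\alpha$, that is orthogonal to $Z$. It contains both or neither of each pair $p,a$. Working outwards from the innermost triangles, it also contains both or neither of each pair $c,q$. So it is a sum of vectors $x_\alpha$. Thus Lemma~\ref{lem:solve} applies, with one non-port of each $x_\alpha$ in $B$ and the others in $D$. Only the reversed arcs contribute to $\varphi(x_\alpha,x_\beta)$, so the resulting graph is $H$.
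\end{proof}

\begin{lemma}\label{lem:order}
If there is a rich class of systems of type $1$, then there is one in which the ports of each member have a linear order with $\varphi(a,b)=[a<b]$ for all $a,b$ in different rows.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:triangles}, the members without directed triangles form a rich class. In any restriction of such a member, a shortest directed cycle has no chord. So it has length $4$ and alternates between two rows.

Suppose that a port $a$ of row $i$ lies on such a cycle $C$ using row $j$, and on such a cycle $a\to u\to a'\to v\to a$ using row $j'\ne j$. As there is no directed triangle, the arcs between $C$ and a port of row $j'$ all have the same direction. So a port $w$ of $C$ in row $j$ satisfies $v\to w\to u$. Then either direction of the arc between $w$ and $a'$ creates a directed triangle.

Thus each port lies on such cycles with at most one other row, its \emph{partner}. By refining, we may assume that the ports of a row all have the same partner or all have none. We can keep a third of the rows so that no row is kept together with its partner. No directed cycle remains.
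\end{proof}

\begin{lemma}\label{lem:interval}
The class in Lemma~\ref{lem:order} can be chosen so that the ports adjacent to any $y\in X$ form an interval of the order.
\end{lemma}
\begin{proof}
A \emph{switch} of $y$ is a rainbow triple of ports $a<b<c$ with $\varphi(y,a)\ne\varphi(y,c)$. Call $y$ \emph{wild} if it has three switches
\[a_1<b_1<c_1\ <\ a_2<b_2<c_2\ <\ a_3<b_3<c_3\]
using nine different rows. Suppose that there is a long uniform sequence whose cells each consist of a wild vertex and its nine ports. In every cell form $u_i=a_i+c_i$ for $i=1,2,3$. All these vertices together form an independent set. In its own cell, $u_i$ is adjacent only to $y$ and $b_i$. It is anticomplete to earlier cells, and has constant adjacencies, $\alpha_i$ to later copies of $y$ and $\gamma_i$ to later ports.

Reserve the copies of $b_1$ in many initial cells; below, $d,d',d''$ denote fresh reserved ports. Divide the other cells into consecutive threes. From the last cell of each three, put $u_1,u_2,u_3$ into $Z$, put $y$, $b_1+d$, and $b_2+d'$ into $D$, and let
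\[x=b_3+y+(b_1+d)+(b_2+d').\]
Then $x$ is orthogonal to the vertices $u_i$ of this cell and of later cells, and has adjacency $\alpha_i+\gamma_i$ to earlier copies of $u_i$ in unreserved cells. If $\alpha_i+\gamma_i=1$ for some $i$, we correct $x$ as follows. From the middle cell, put $u_i$ into $Z$, and add $y$ to both $D$ and $x$. Now $x$ has adjacency $\gamma_j$ to earlier copies of $u_j$. If $\gamma_j=1$ for some $j$, then from the first cell put $u_j$ into $Z$, and add $b_j+d''$ to both $D$ and $x$.

After these corrections every $x$ is orthogonal to $Z$. The matrix between $Z$ and $D$ is block triangular with nonsingular diagonal blocks. By Lemma~\ref{lem:solve}, the vectors $x$ are the ports of a safe ported graph, however the reserved ports are allocated. All reserved ports have the same values of $\varphi$ on the unreserved cells. So the allocation affects $\varphi(x,x')$ only through the sum of $[p<p']$ over reserved ports $p$ in $x$ and $p'$ in $x'$. Fix the ports $d''$ to be the smallest reserved ones. If each pair $d,d'$ is consecutive, the resulting tournament does not depend on where these pairs are placed. Choose a transitive subtournament $x_1\to\dots\to x_{3n_0}$ of it. Now, for each $t$, interleave the pairs $d,d'$ of $x_{3t-2}$ and $x_{3t}$ on four consecutive reserved ports. This reverses exactly the arcs between $x_{3t-2}$ and $x_{3t}$, contrary to Lemma~\ref{lem:triangles}.

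Hence we may assume that no vertex is wild. Given $y$, take a switch with the least last port and delete its rows. Among the ports after it, again take a switch with the least last port and delete its rows. We skip a step if there is no such switch. The order is now divided into at most three intervals without switches. In such an interval, let $a$ be the first port and $b$ the first port in another row. Every port $c$ of the interval in a third row has $\varphi(y,c)=\varphi(y,a)$. So after deleting at most $12$ rows in total, the neighborhood of $y$ is an interval or the complement of one. By refining, we may assume that the deleted rows and the alternative are the same for all $y$. Complement between $X$ and the ports if necessary.
\end{proof}

We also use a simple partition principle. Suppose that each vertex of a set divides the other vertices into at most four classes, and that some triples are declared \emph{bad}. Call a sequence of disjoint bad triples \emph{consistent} if, for each vertex in one of them, all later triples lie in a single class of that vertex. If no consistent sequence has length $n$, then the set can be partitioned into at most $67^n$ parts without bad triples. To see this, choose a bad triple, make its vertices singletons, and apply induction to the $4^3$ classes that they determine.

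\begin{proof}[Proof of Proposition~\ref{prop:circle}]
Suppose otherwise, and take a rich class from Lemma~\ref{lem:interval}. Let $s=21n_0$. We bound the exponent of its members with $6s+1$ rows, using~\eqref{eq:exp} freely.

Divide the ordered ports into consecutive blocks $B_1,\dots,B_t$, each meeting at least $s$ and at most $2s$ rows. A vertex whose adjacent ports lie in at most three blocks is anticomplete to some row. Such vertices form at most $6s+1$ independent sets of $F$, and we discard them. For any other $y\in X$, let $\ell(y)$ and $r(y)$ be the indices of the first and last blocks containing a neighbor of $y$. We call them the \emph{ends} of $y$, and we have $r(y)\ge\ell(y)+3$. Two vertices with the same ends have the same neighborhood in some row, so they are nonadjacent in $F$. We may assume that $\ell$ and $r$ are each constant modulo $6$. Two ends are \emph{close} if they differ by at most $2$. This is now an equivalence relation on the ends that occur.

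A \emph{handle} at an end $p$ of $y$, where $1<p<t$, consists of ports $a\in B_{p-1}$, $b\in B_p$, and $c\in B_{p+1}$. The non-port $a+c$ is adjacent to $y$ and to the \emph{middle port} $b$. It is nonadjacent to every vertex of $X$ with no end close to $p$, and to every port outside these three blocks. We use at most $s$ ports at a time, so they can be chosen greedily in distinct rows.

\medskip
\textbf{Claim 1}: $F$ has bounded exponent on each set where $\ell$ is constant, and on each set where $r$ is constant.

By symmetry, suppose that $\ell$ is constant. Discard the vertices with $r(y)=t$, which are independent in $F$. For $r(y)<r(y')$, write $y\to y'$ if they are adjacent and $y'\to y$ otherwise. The classes of $y$ are its out-neighbors, its in-neighbors, and the vertices with the same $r$. The bad triples are the directed triangles.

In a consistent sequence, all values of $r$ are distinct. Given one of length $n_0$, take a handle at $r(y)$ for each of its vertices $y$, with middle port $b_y$. Apply Lemma~\ref{lem:solve} with the vertices $a+c$ as $Z$ and the vertices $y$ as $D$. We obtain ports $x_y=b_y+y$. For $r(y)<r(y')$ we have $\varphi(y,b_{y'})=0$ and $\varphi(b_y,y')=\varphi(b_y,b_{y'})=1$, so $\varphi(x_y,x_{y'})=\varphi(y,y')$. This contradicts Lemma~\ref{lem:triangles}. So there is a bounded partition into parts without directed triangles. In each part, the edges of $G$ between different values of $r$ form a comparability graph containing $F$. This proves Claim 1.

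\medskip
By Claim 1, we may assume that $\ell(y)\ge3$ and $r(y)<t$ for all $y$. Call a pair $y,y'$ \emph{generic} if no two of its four ends are close. For such a pair, let
\[\delta(y,y')=\varphi(y,y')+[\text{the ends of $y$ and $y'$ alternate}].\]

\textbf{Claim 2}: There is a bounded partition of $X$ such that $\delta$ is constant on the generic pairs of each part.

The four classes of $y$ are the vertices with an end close to $\ell(y)$, the other vertices with an end close to $r(y)$, and the remaining vertices divided by the value of $\delta(y,\cdot)$. A triple is bad if its three pairs are generic and $\delta$ is not constant on them. The first two classes contain no generic pair, so all pairs in a consistent sequence are generic.

Given a consistent sequence of length $n_0$, take handles at both ends of each of its vertices $y$, with middle ports $b_y$ and $b'_y$, and take a port $d_y\in B_1$. Apply Lemma~\ref{lem:solve} with the vertices $a+c$ as $Z$, and with the vertices $y$ and $b'_y+d_y$ as $D$. We obtain ports $x_y=b_y+y+b'_y+d_y$. For $y'\ne y$, the vector $b_y+y+b'_y$ is orthogonal to $b_{y'}$, $b'_{y'}$, and $d_{y'}$, and its adjacency to $y'$ is $\delta(y,y')$. Hence
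\[\varphi(x_y,x_{y'})=\delta(y,y')+[d_y<d_{y'}].\]
Allocate the ports $d_y$ so that the triples appear in order. Within each triple, let the pair with the exceptional value of $\delta$ receive the first and last ports. Then the ports $x_y$ form a uniform sequence of directed triangles, contrary to Lemma~\ref{lem:triangles}.

So there is a bounded partition into parts without bad triples. Suppose that a part has two generic pairs with different values of $\delta$. A generic pair of the part that is also generic to all their vertices would have both values, which is impossible. Every vertex not generic to all of them has an end close to one of their at most eight ends. So the part splits into nine sets without generic pairs. This proves Claim 2.

\medskip
We may now assume that $\delta$ is constant. By Claim 1, the edges of $F$ whose vertices have the same $\ell$ or the same $r$ form a graph of bounded exponent. Each other edge is either generic or \emph{touching}, meaning that it can be written as $yy'$ with $r(y)$ close to $\ell(y')$. Let $Y\subseteq X$ and $w=\omega(Y)$.

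Suppose that $\delta=1$. Then a generic pair is adjacent exactly when its intervals $[\ell,r]$ are nested or disjoint. Each of these two relations gives a comparability graph, so the generic edges in $Y$ need at most $w^2$ colors. Direct the touching edges from left to right. Alternate vertices of a directed path form a clique, so these edges need at most $2w$ colors.

Suppose that $\delta=0$. Place the classes of close ends in order around a circle, and draw each $y\in Y$ as a chord between its two classes. The generic edges of $G[Y]$ are exactly the pairs of chords that cross with four distinct ends. They form a circle graph, which has a coloring with $7w^2$ colors by Theorem~\ref{thm:dm}. The chords of one color form an outerplanar multigraph on the classes, so its vertices have a proper $3$-coloring. Give $y$ the color of the class of $\ell(y)$ as a second coordinate. This coloring with $21w^2$ colors is proper on both the generic and the touching edges.

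In both cases $e(F)$ is bounded, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails for $H$. By Propositions~\ref{prop:find} and~\ref{prop:clean}, the clean multicovers form a rich class. By Proposition~\ref{prop:join}, there is a rich class of systems of type $0$ or of type $1$. This contradicts Proposition~\ref{prop:line} or Proposition~\ref{prop:circle}.
\end{proof}

\section{Further discussions}\label{sec:discuss}
Every pivot-minor is a vertex-minor, so Theorem~\ref{thm:main} also holds with an excluded vertex-minor. It thus extends both theorems of~\cite{CKO} to all excluded graphs, with polynomial bounds.

The exponent $d$ has to depend on $H$, as it already does for bounded rank-width~\cite{BP}. Indeed, let $J$ be a triangle-free graph with fractional chromatic number greater than $2^d$. Its $n$-th lexicographic power has clique number $2^n$ and chromatic number greater than $2^{dn}$. These powers have bounded rank-width, so they all exclude some fixed pivot-minor.

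Our proof uses Ramsey's theorem repeatedly and gives a very large $d$. We do not know whether $d$ can be bounded by a polynomial in $\abs{V(H)}$.

\end{document}
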